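\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
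\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Quadratic Chabauty and $p$-adic $L$-functions in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X/\Q$ be a curve dominated by $X_0(N)$, or by any modular curve whose level structure contains the scalars, and let $p$ be any prime of good reduction. We show that the cyclotomic $p$-adic $L$-functions of the newforms in the Jacobian of $X$ give explicit quadratic Chabauty equations for $X(\Q)$. The newforms may have any rank, level and multiplicity, and need not be ordinary. Neither a rational point nor an auxiliary quadratic field is used. The equations have finitely many solutions under a numerical condition that is optimal under standard conjectures, and that holds for every Atkin--Lehner quotient of $X_0(N)$ of genus at least $2$. This extends a theorem of Hashimoto on simple new quotients of analytic rank $1$ at ordinary primes.
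\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth, projective, geometrically connected curve $X/\Q$ of genus $g\geq 2$, with Jacobian $J$, and a prime $p$ at which $X$ has good reduction. Quadratic Chabauty \cite{BD1,BD2} turns polynomial relations between $p$-adic heights and logarithms on $J(\Q)$ into locally analytic equations for $X(\Q)$ inside $X(\Q_p)$. The coefficients of these relations are usually found by evaluating heights at known rational points.

Hashimoto \cite{Has} showed that they can sometimes be read off from $p$-adic $L$-values instead. Suppose that $X$ is a quotient of $X_0(N)$ whose Jacobian is simple and new, and that the associated newform $f$ has analytic rank $1$. She proves that the height equals $\sum_\sigma\alpha_\sigma\log_{f^\sigma dq/q}^2$, where each $\alpha_\sigma$ is a quotient of two $p$-adic Gross--Zagier formulas. Her theorem requires $p$ to be odd, ordinary, and split in the coefficient field of $f$. It also requires an imaginary quadratic field of class number one in which all primes dividing $Np$ split and for which the twisted central value of $f$ is nonzero. For many $N$ there is no such field.

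We remove all of these hypotheses, including the one on the rank. Let $\bL_f(s)$ be the cyclotomic $p$-adic $L$-function of $f$ with values in the Dieudonn\'e module, centered at $s=0$. Let $W_f$ be the line spanned by the first Taylor coefficient of $(1-\varphi)^{-2}\bL_f(s)$ that lies outside the Hodge filtration. Theorem~\ref{thm:splitting} says that if this is the $n$th coefficient, then the height attached to the splitting $W_f$ has rank at most $n-1$. In analytic rank $1$ the line always exists and its height is identically zero. Accordingly, put $n_f=1$ in analytic rank at most $1$, and $n_f=n$ otherwise.

The main result is Theorem~\ref{thm:main}. We arrange the local heights at $p$, taken with respect to the lines $W_f$, into a symmetric $g\times g$ matrix $R_p(x)$. It has one block for each newform $f$ in $J$, of size equal to the multiplicity $m_f$. Every $x\in X(\Q)$ then satisfies
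\[
\rank\,(R_p(x)+C+\tau I)_f\leq n_f-1\qquad\text{for all }f,
\]
for some scalar $\tau$ and some $C$ in the finite set of local contributions away from $p$. These equations have finitely many solutions in $X(\Q_p)$ as soon as
\[
\kappa:=\sum_f\max(0,\,m_f-n_f+1)\geq2.
\]
This covers the whole range of the usual quadratic Chabauty inequality, with $\sum m_fn_f$ in place of the Mordell--Weil rank. It also holds whenever $J$ contains two newforms of analytic rank at most $1$, whatever its other factors are. We deduce that the theorem applies to every Atkin--Lehner quotient of genus at least $2$, at every good prime (Corollary~\ref{cor:AL}). Under standard conjectures, heights and logarithms satisfy no further relations, and the condition $\kappa\geq2$ cannot be weakened (Proposition~\ref{prop:sharp}). This optimality statement is our only conditional result.

The proof uses Kato's Euler system \cite{Kato} and no $p$-adic Gross--Zagier formula. For elliptic curves, the role of the line $W_f$ is predicted by the conjecture of Bernardi and Perrin-Riou \cite{BPR}, and is implicit in Perrin-Riou's leading term formula \cite{PR93}; see also \cite{KP,Cas}. Section~\ref{sec:L} adapts ideas of Perrin-Riou and Rubin \cite{Rub94}, in a form that needs neither finiteness of Tate--Shafarevich groups nor nondegeneracy of heights. Determinants of heights were used in quadratic Chabauty by Balakrishnan and Dogra \cite{BD2}. Our description of local heights through the Poincar\'e torsor follows \cite{EL,BMS,DHS}. The use of CM points to control Chow--Heegner points is due to Dogra and Le Fourn \cite{DLF}, who proved finiteness of the quadratic Chabauty set for $X_0^+(N)$ and $X_{\mathrm{ns}}^+(N)$ with $N$ prime. We give no new algorithms for local heights; for the contributions away from $p$ on $X_0(N)^*$, see \cite{ADK}.

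Section~\ref{sec:background} collects known results. Section~\ref{sec:L} constructs the lines $W_f$. Section~\ref{sec:QC} derives the equations, proves finiteness, and treats examples.

\section{Background and notation}\label{sec:background}

\subsection{Newforms and modular curves}
All newforms have weight $2$ and trivial character. We fix embeddings of $\overline\Q$ into $\C$ and $\overline\Q_p$, and regard Galois conjugate newforms as distinct. The letter $F$ denotes a finite extension of $\Q_p$, enlarged when necessary.

Let $f$ be a newform of level prime to $p$, with coefficient field $E_f$ and abelian variety $A_f$. Put $V_f=V_pA_f\otimes_{E_f\otimes\Q_p}F$, and fix a symplectic form $V_f\times V_f\to F(1)$. We write $D(\cdot)$ for $D_{\mathrm{cris}}(\cdot)$. The space $D(V_f)$ has dimension $2$, and $\Fil^0D(V_f)$ is a line. The eigenvalues of $\varphi$ are $\alpha^{-1}$ and $\beta^{-1}$, where $\alpha,\beta$ are the roots of $x^2-a_p(f)x+p$. Neither eigenvalue is $1$ or $p^{-1}$. If $k$ is a finite extension of $\Q_\ell$ with $\ell\neq p$, then
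\begin{equation}\label{eq:acyclic}
H^i(k,V_f)=0\quad\text{for all }i,
\end{equation}
by finiteness of $A_f(k)_{\mathrm{tors}}$, local duality and the Euler characteristic formula. Let $\Sel(V_f)$ be the Bloch--Kato Selmer group over $\Q$.

\begin{theorem}[{\cite{GZ,KL}, \cite[Theorem~1.1]{BSW}}]\label{thm:GZK}
Having analytic rank $0$, $1$, or at least $2$ is invariant under Galois conjugation. In analytic rank $0$ we have $\Sel(V_f)=0$. In analytic rank $1$ the group $\Sel(V_f)$ is a line, and it injects into $H^1(\Q_p,V_f)$.
\end{theorem}

A \defi{modular curve} will mean $Y=X_H$, where $H\subset\GL_2(\widehat\Z)$ is open, contains the scalars, and has surjective determinant. Its Jacobian $J_Y$ is isogenous to a product of varieties $A_f$. By Manin--Drinfeld, the cusps all have the same class $\xi\in\Pic(Y)\otimes\Q$.

The Hecke correspondences $T_a$, for $a\in\GL_2(\widehat\Z\otimes\Q)$, span $\End_\Q(J_Y)\otimes\Q$. Indeed, the $\overline\Q_p$-cohomology of $Y$ in degree $1$ is a sum of terms $\pi^H\otimes r_\pi$, where the Hecke modules $\pi^H$ are simple and pairwise nonisomorphic, and so are the Galois representations $r_\pi$. The Hecke algebra therefore maps onto the commutant of the Galois action.

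\subsection{CM points}

\begin{lemma}\label{lem:CM}
Let $D$ be a $\Q$-rational divisor of degree zero on $Y$, supported on cusps and CM points. If $f$ has analytic rank at least $2$, then every homomorphism $J_Y\to A_f$ over $\Q$ sends $D$ to a torsion point.
\end{lemma}

\begin{proof}
Let $u$ be such a homomorphism, and let $y$ have CM by an order of $K$. The Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem~1.2]{YZZ} has no ramification hypotheses. For the trivial character, it expresses the N\'eron--Tate height of the trace of $u(y-\xi)$ to $K$ as a linear combination of the values $L'(f^\sigma/K,1)$. These vanish, since $L(f^\sigma,s)$ is a factor of $L(f^\sigma/K,s)$. So the trace to $K$, and hence the trace to $\Q$, is torsion. The cusps contribute torsion.
\end{proof}

\subsection{\texorpdfstring{$p$}{p}-adic heights}\label{sec:heights}
Put $\chi_p=\log_p$, with $\log_pp=0$, and $\chi_\ell=-\log_p(\ell)\ord_\ell$ for $\ell\neq p$. Let $W\subset H^1_{\dR}(X_F)$ be an isotropic complement to the holomorphic differentials.

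We first recall the height of Coleman and Gross \cite{CG}. The universal vector extension $J^\natural$ of $J$ parametrizes differentials of the third kind modulo logarithmic ones, and its logarithm $\Psi$ takes values in $H^1_{\dR}(X_{\Q_p})$. Let $\omega_1,\dots,\omega_g$ be a basis of holomorphic differentials. Let $\lambda_i$ be the linear forms on $H^1_{\dR}(X_F)$ that kill $W$ and satisfy $\lambda_i(\omega_j)=\delta_{ij}$. For disjoint divisors $D,E$ of degree zero,
\begin{equation}\label{eq:CG}
h_p(D,E)=\int_E\Big(\nu-\sum_i\lambda_i(\Psi\nu)\,\omega_i\Big),
\end{equation}
where $\nu$ is any differential of the third kind with residue divisor $D$. This pairing is symmetric because $W$ is isotropic. For $\ell\neq p$, the pairing $h_\ell$ is a multiple of N\'eron's.

Let $\calP$ be the Poincar\'e bundle on $J\times J$, normalized so that its pullback along $x\mapsto([x-b],c)$ has class $c$. Let $\calP^\times$ be the complement of the zero section. Disjoint divisors $D,E$ give a point $\langle D,E\rangle$ of $\calP^\times$. The rule $h_v(t\langle D,E\rangle)=\chi_v(t)+h_v(D,E)$, extended by biadditivity, defines a function on $\calP^\times(\Q_v)$ \cite{MT,Col,DHS}. It is locally analytic for $v=p$ and locally constant otherwise. At good $\ell\neq p$ it vanishes on $\Z_\ell$-points. At a rational point above $(P,Q)$, the sum $\sum_vh_v$ is the global height $h(P,Q)$.

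By Besser \cite{Bes}, $h$ agrees with Nekov\'a\v{r}'s height \cite{Nek} on $V_pJ$, where we identify $D(V_pJ)$ with $H^1_{\dR}(X_{\Q_p})$. Both heights depend affinely on $W$, so the comparison extends to coefficients in $F$. An overall sign will play no role.

We spell out Nekov\'a\v{r}'s definition for $V=V_f$ and a line $W\neq\Fil^0D(V)$. Let $\Sigma$ consist of $p$, $\infty$ and the bad primes, and let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$. A class $y\in\Sel(V)$ defines, by duality, an extension of $G_\Sigma$-representations
\begin{equation}\label{eq:ext}
0\to F(1)\to M\to V\to0
\end{equation}
that is crystalline at $p$. Let $\iota\colon D(V)\to D(M)$ be the unique $\varphi$-equivariant section. Given $x\in\Sel(V)$, choose a lift $\tilde x\in H^1(G_\Sigma,M)$, and let $w\in W$ satisfy $\exp(w)=\loc_px$. Then
\begin{equation}\label{eq:Nek}
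h_W(x,y)=\chi_p\big(\loc_p\tilde x-\exp(\iota w)\big)+\sum_{\ell\neq p}\chi_\ell(\loc_\ell\tilde x).
\end{equation}
Here each argument is viewed in $H^1(\Q_v,F(1))\subset H^1(\Q_v,M)$.

Choose a basis $\omega,\eta$ of $D(V)$ with $\omega\in\Fil^0$ and with symplectic product $\pm1$. Define $\log x$ by $\loc_px=\exp(\log(x)\eta)$; on points this is $\pm\int\omega$. For the appropriate sign of $\eta$, which we fix, the change of splitting formula reads
\begin{equation}\label{eq:change}
h_{F(\eta-t\omega)}(x,y)=h_{F\eta}(x,y)-t\log(x)\log(y).
\end{equation}

\section{The leading term of the cyclotomic \texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-function}\label{sec:L}

This section extracts from the $p$-adic $L$-function a splitting for which the height degenerates. The key step is Proposition~\ref{prop:norm}, which places a universal norm in the radical of a suitable height.

\begin{assumption}
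The newform $f$ has level prime to $p$. We allow $p=2$, and write $V=V_f$.
\end{assumption}

Let $\Q_n$ be the layers of the cyclotomic $\Z_p$-extension, $\Gamma$ its Galois group, $\sigma$ a generator, and $\langle\cdot\rangle\colon\Gamma\to1+2p\Z_p$ the cyclotomic character. Put $\Lambda=\calO_F[[\Gamma]][1/p]$. Let $\calH\supset\Lambda$ be the algebra of locally analytic distributions on $\Gamma$, and write $\mu(s)=\int\langle x\rangle^s\mu$ for $\mu\in\calH$. Then $\mu(0)=0$ exactly when $\mu\in(\sigma-1)\calH$. Iwasawa cohomology is taken along this tower, with $p$ inverted. The bottom class of an Iwasawa class $y$ is written $y_0$.

\subsection{Perrin-Riou's regulator}
Let $M$ be one of $V$, $F(1)$, or an extension \eqref{eq:ext}, restricted to $G_{\Q_p}$. It is crystalline with Hodge--Tate weights in $\{0,1\}$, and $1-\varphi$ is invertible on $D(M)$. Put
\[
e(\varphi)=(1-p^{-1}\varphi^{-1})(1-\varphi)^{-1}.
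\]
This operator is zero on $D(F(1))$. On $D(V)$ it is invertible and equals $p^{-1}(p+1-a_p(f))(1-\varphi)^{-2}$.

Let $\calB$ be the ring of power series in $\pi$ converging on the open unit disk, with its usual operators $\varphi$ and $\psi$. Let $\Delta$ be the torsion subgroup of $\Gal(\Q_p(\mu_{p^\infty})/\Q_p)$, and let $\calN$ be the $\Delta$-invariant part of $(\calB\otimes D(M))^{\psi=1}$. We use the following facts.
\begin{enumerate}[label=(\alph*)]
\item There is a functorial embedding $H^1_{\Iw}(\Q_p,M)\subset\calN$, under which $\exp^*(y_0)=(1-p^{-1}\varphi^{-1})y|_{\pi=0}$ \cite[Theorems II.6, II.8, A.3]{Ber}.
\item Let $\nabla=\log\sigma/\log_p\langle\sigma\rangle$ and $u\in\calN$. Then $\nabla u$ lies in the $\calH$-module $D^\dagger_{\mathrm{rig}}(M)^{\psi=1}$. The map $y\mapsto y_0$ extends to this module and kills multiples of $\sigma-1$, and $(\nabla u)_0=\exp((1-p^{-1}\varphi^{-1})u|_{\pi=0})$ \cite[Theorem II.3]{Ber}.
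\item The map $1-\varphi\colon(\calB\otimes D(M))^{\psi=1}\to\calB^{\psi=0}\otimes D(M)$ has kernel $\bigoplus_{j\geq0}D(M)^{\varphi=p^{-j}}(j)$ and cokernel $\bigoplus_{j\geq0}(D(M)/(1-p^j\varphi))(j)$ \cite[\S2.2]{PR94}.
\end{enumerate}
In (c) only $j=1$ can contribute, and that term has no $\Delta$-invariants. So $1-\varphi$, followed by the inverse Mellin transform, gives an $\calH$-linear isomorphism
\[
\calL\colon\calN\xrightarrow{\sim}\calH\otimes_F D(M),\qquad\calL(u)(0)=(1-\varphi)u|_{\pi=0}.
\]
Its restriction to $H^1_{\Iw}(\Q_p,M)$ is Perrin-Riou's regulator. The next lemma is a formula of hers \cite{PR93}. We prove it because we need to allow the eigenvalue $p^{-1}$.

\begin{lemma}\label{lem:PR}
Let $y\in H^1_{\Iw}(\Q_p,M)$. Then $\exp^*(y_0)=e(\varphi)\calL(y)(0)$. If $\calL(y)(0)=0$, then
\[
y_0=\exp\big(e(\varphi)\calL(y)'(0)\big).
\]
\end{lemma}

\begin{proof}
The first formula follows from (a). If $\calL(y)(0)=0$, then $y=(\sigma-1)u$ with $u\in\calN$, and
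\[
\calL(y)'(0)=\log_p\langle\sigma\rangle\,(1-\varphi)u|_{\pi=0}.
\]
Since $\log\sigma/(\sigma-1)\in1+(\sigma-1)\calH$, we have $y_0=\log_p\langle\sigma\rangle\,(\nabla u)_0$. Now apply (b).
\end{proof}

\subsection{Heights of universal norms}

\begin{proposition}\label{prop:norm}
Let $z\in H^1_{\Iw}(G_\Sigma,V)$ satisfy $z_0\in\Sel(V)$, and put $w=e(\varphi)\calL(\loc_pz)'(0)$. Then $\loc_pz_0=\exp(w)$. If a line $W\neq\Fil^0D(V)$ contains $w$, then $h_W(z_0,y)=0$ for every $y\in\Sel(V)$.
\end{proposition}

\begin{proof}
We have $\exp^*(\loc_pz_0)=0$, and $e(\varphi)$ is invertible on $D(V)$. Lemma~\ref{lem:PR} gives $\calL(\loc_pz)(0)=0$ and $\loc_pz_0=\exp(w)$. Now fix $y$, and let $M$ be the extension \eqref{eq:ext}.

We first lift $z$ to $M$. Choose stable lattices $0\to\calO_F(1)\to T_M\to T\to0$. After scaling, $z=(z_n)$ with $z_n\in H^1(G_n,T)$, where $G_n\subset G_\Sigma$ is the subgroup fixing $\Q_n$. The obstruction to lifting $z_n$ lies in $H^2(G_n,\calO_F(1))$. The field $\Q_n$ has class number prime to $p$ and a single place above $p$. By Kummer theory and the description of the Brauer group, $H^2(G_n,\calO_F(1))$ therefore injects into the sum of the groups $H^2(\Q_{n,v},\calO_F(1))\simeq\calO_F$ over finite $v\nmid p$. Each $\loc_vz_n$ is torsion by \eqref{eq:acyclic}, so the obstruction vanishes. By compactness, $z$ lifts to some $\tilde z\in H^1_{\Iw}(G_\Sigma,M)$. We evaluate \eqref{eq:Nek} with $\tilde x=\tilde z_0$.

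Let $\ell\neq p$. Universal norms are unramified at $\ell$ \cite[Appendix~B.3]{Rub00}. The group $H^1_{\mathrm{ur}}(\Q_\ell,M)$ has the same dimension as $H^0(\Q_\ell,M)=0$. Hence $\loc_\ell\tilde z_0=0$.

At $p$, let $c\in H^1_{\Iw}(\Q_p,F(1))$ come from the norm compatible system $(1-\zeta_{p^n})_n$, so that $c_0$ is the Kummer class of $p$. Then $\calL(c)(0)\neq0$, since otherwise Lemma~\ref{lem:PR} would give $c_0=0$. The vector $\calL(\loc_p\tilde z)(0)$ maps to zero in $D(V)$, so it lies in the line $D(F(1))$. Thus there is $t\in F$ such that $z^\flat=\loc_p\tilde z-tc$ satisfies $\calL(z^\flat)(0)=0$.

The operator $e(\varphi)$ kills the first summand of $D(M)=D(F(1))\oplus\iota D(V)$. Hence $e(\varphi)\calL(z^\flat)'(0)=\iota w$, and Lemma~\ref{lem:PR} gives
\[
\loc_p\tilde z_0-\exp(\iota w)=tc_0.
\]
Since $\log_pp=0$, the term at $p$ in \eqref{eq:Nek} vanishes too.
\end{proof}

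\subsection{The degenerate splitting}
Let $\mathbf H^i$ be the Iwasawa cohomology of $V$ over $\Z[1/p]$, and let $\mathbf z\in\mathbf H^1$ be Kato's zeta element. Kato \cite[Theorems 12.4, 12.5]{Kato} proves that $\mathbf H^1$ is free of rank one over $\Lambda$, that $\mathbf z\neq0$, and that
\begin{equation}\label{eq:Kato}
\operatorname{length}\mathbf H^2_{(\sigma-1)}\leq\operatorname{length}(\mathbf H^1/\Lambda\mathbf z)_{(\sigma-1)}.
\end{equation}
(The additional local term in his inequality is zero when the reduction is good.) The \defi{cyclotomic $p$-adic $L$-function} of $f$ is $\bL_f=\calL(\loc_p\mathbf z)$. Define scalar functions $a_f$ and $b_f$ by
\[
(1-\varphi)^{-2}\bL_f(s)=b_f(s)\eta-a_f(s)\omega.
\]

\begin{theorem}\label{thm:splitting}
\hfill
\begin{enumerate}
\item Let $n$ be any integer with $b_f^{(n)}(0)\neq0$, and put $\gamma=a_f^{(n)}(0)/b_f^{(n)}(0)$. Then $n\geq1$, and the pairing
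\[
h_{F(\eta-\gamma\omega)}=h_{F\eta}-\gamma\,\log\otimes\log
\]
has rank at most $n-1$ on $\Sel(V)$.
\item If $f$ has analytic rank $1$, then $b_f$ is not identically zero, and for $n=\ord_{s=0}b_f$ this pairing is zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $z$ generate $\mathbf H^1$. Write $\mathbf z=\mu z$ and $k=\ord_{s=0}\mu$. By \eqref{eq:acyclic}, the descent sequence takes the form
\[
0\to\mathbf H^1/(\sigma-1)\to H^1(G_\Sigma,V)\to\mathbf H^2[\sigma-1]\to0.
\]
So $z_0\neq0$, and \eqref{eq:Kato} gives $\dim H^1(G_\Sigma,V)\leq k+1$. With $w=e(\varphi)\calL(\loc_pz)'(0)$, Lemma~\ref{lem:PR} gives
\begin{equation}\label{eq:taylor}
e(\varphi)\bL_f(s)=\mu(s)\big(\exp^*(\loc_pz_0)+sw+O(s^2)\big).
\end{equation}
The left side is a nonzero constant times $b_f\eta-a_f\omega$. Since $\exp^*$ takes values in $\Fil^0$, we get $\ord_{s=0}b_f\geq k+1$.

In the situation of (1), therefore,
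\[
n\geq k+1\geq\dim H^1(G_\Sigma,V)\geq\dim\Sel(V).
\]
If any inequality is strict, the claim is trivial. Otherwise $z_0\in\Sel(V)$, and the $n$th coefficient of \eqref{eq:taylor} is a nonzero multiple of $w$. Thus $Fw=F(\eta-\gamma\omega)$, and Proposition~\ref{prop:norm} puts the nonzero class $z_0$ in the radical.

For (2), Theorem~\ref{thm:GZK} shows that $\Sel(V)$ maps isomorphically onto the Bloch--Kato line in $H^1(\Q_p,V)$. This line is its own annihilator. By global reciprocity and \eqref{eq:acyclic}, $\loc_pz_0$ annihilates it. Hence $z_0$ lies in $\Sel(V)$ and spans it. Then $\exp(w)=\loc_pz_0\neq0$, so $w\notin\Fil^0$. By \eqref{eq:taylor} we have $\ord_{s=0}b_f=k+1$ and $Fw=F(\eta-\gamma\omega)$. Proposition~\ref{prop:norm} finishes the proof.
\end{proof}

\begin{definition}\label{def:Wf}
Let $n=\ord_{s=0}b_f$. Put $\gamma_f=a_f^{(n)}(0)/b_f^{(n)}(0)$ if $n<\infty$, and $\gamma_f=0$ otherwise. Let $W_f=F(\eta-\gamma_f\omega)$ and $h_f=h_{W_f}$. Put $n_f=1$ if $f$ has analytic rank at most $1$, and $n_f=n$ otherwise.
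\end{definition}

Theorems~\ref{thm:GZK} and \ref{thm:splitting} give, for every $f$,
\begin{equation}\label{eq:rank}
\rank h_f\leq n_f-1.
\end{equation}

\begin{remark}[Computing the splitting]\label{rem:compute}
Suppose $V$ is indecomposable at $p$. We have $\alpha\neq\beta$ \cite{CE}. Write $\omega=\omega_\alpha+\omega_\beta$, where $\varphi\omega_\alpha=\alpha^{-1}\omega_\alpha$ and $\varphi\omega_\beta=\beta^{-1}\omega_\beta$. Up to normalization,
\[
\bL_f=L_\alpha\omega_\alpha+L_\beta\omega_\beta,
\]
where $L_\alpha$ and $L_\beta$ come from the two $p$-stabilizations of one modular symbol. This is \cite[Theorem~16.6]{Kato} for slope less than $1$, and \cite[Theorem~1.2.1]{Han} for slope $1$ and odd $p$. Both functions can be computed with overconvergent modular symbols \cite{PS}. Take $\eta$ with $\omega_\beta=\delta\eta$; for ordinary $f$ with unit root $\alpha$ this is the unit root splitting. Put $\ell_\alpha=(1-\alpha^{-1})^{-2}L_\alpha^{(n)}(0)$, and likewise for $\beta$. Then
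\begin{equation}\label{eq:gamma}
W_f=F(\ell_\alpha\omega_\alpha+\ell_\beta\omega_\beta),\qquad\gamma_f=\frac{\ell_\alpha}{\delta(\ell_\alpha-\ell_\beta)}.
\end{equation}
The scaling of the modular symbol cancels, so no complex period or Petersson norm is needed. For ordinary CM forms, where $V$ decomposes at $p$, the function $\bL_f$ is expressed through Katz's $p$-adic $L$-function in \cite{LLZ}.

In analytic rank $1$, the equality $\ord_{s=0}b_f=1$ is part of a conjecture of Perrin-Riou; see \cite{BDV,BSTW} for odd $p$. Our proofs use nothing from this remark.
\end{remark}

\section{Quadratic Chabauty}\label{sec:QC}

We now turn \eqref{eq:rank} into equations for rational points.

\begin{assumption}\label{hyp:qc}
\hfill
\begin{enumerate}
\item The curve $X$ has genus $g\geq2$, and there is a nonconstant morphism $\phi\colon Y\to X$ over $\Q$ from a modular curve;
\item $X$ has good reduction at $p$.
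\end{enumerate}
\end{assumption}

\subsection{The matrix of local heights}
Let $f_1,\dots,f_g$ be the newforms in $J$, each $f$ being listed with its multiplicity $m_f$. Their levels are prime to $p$. On the $V_f$-isotypic part of $V_pJ\otimes F$, the Weil pairing is the product of the form on $V_f$ and a symmetric form on the multiplicity space. After enlarging $F$, orthonormal bases of the multiplicity spaces give an isometry
\[
V_pJ\otimes F\simeq V_{f_1}\perp\dots\perp V_{f_g}.
\]
From now on all heights are taken with respect to the isotropic splitting $W=\bigoplus_iW_{f_i}$. A point $P\in J(\Q)$ has components $P_i\in\Sel(V_{f_i})$, and $h(P,Q)=\sum_ih_{f_i}(P_i,Q_i)$.

By Faltings's isogeny theorem, $\End_\Q(J)\otimes F$ is the algebra of block diagonal matrices with one $m_f\times m_f$ block for each $f$. The Rosati involution is transposition. We write $(A)_f$ for the $f$-block of $A$. Let $\Sym$ be the space of symmetric block diagonal matrices, and $\Sym^0$ its trace zero part. The N\'eron--Severi rank of $J$ over $\Q$ is $\rho(J)=\dim\Sym=\sum_fm_f(m_f+1)/2$.

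For $P\in J(\Q)$, let $G(P)\in\Sym$ have $f$-block $(h_f(P_i,P_j))_{f_i=f_j=f}$. For a symmetric endomorphism $Z$ we have, by \eqref{eq:rank},
\begin{equation}\label{eq:gram}
h(P,ZP)=\tr(ZG(P)),\qquad\rank\,(G(P))_f\leq n_f-1.
\end{equation}

In place of a base point we use $B=\phi_*B_Y$, where $B_Y$ is a rational cuspidal divisor of degree $d>0$. Define $u\colon X\to J$ by $u(x)=[dx-B]$. Let $Z\in\End_\Q(J)$ be symmetric of trace zero. The bundle $(u,Zu)^*\calP$ has degree $\pm d^2\tr(Z\mid V_pJ)=0$. Call its class $c_Z\in J(\Q)$. The pullback of $\calP$ along
\[
j_Z=(u,\;dZu-c_Z)\colon X\to J\times J
\]
has class $dc_Z-dc_Z=0$. So $j_Z$ lifts to a morphism $\tilde\jmath_Z\colon X\to\calP^\times$ over $\Q$.

Fix such lifts for $Z$ running through a basis $Z_1,\dots,Z_{\rho(J)-1}$ of the symmetric endomorphisms of trace zero. The trace form on $\Sym^0$ is nondegenerate, so we can define $R_v\colon X(\Q_v)\to\Sym^0$ by
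\[
\tr(Z_kR_v(x))=h_v(\tilde\jmath_{Z_k}(x))\qquad\text{for all }k.
\]
The function $R_p$ is locally analytic. For $\ell\neq p$, the function $R_\ell$ is locally constant on a compact set, so it has finite image. Spreading out the lifts shows that $R_\ell=0$ for almost all $\ell$. Hence
\[
S=\Big\{\sum_{\ell\neq p}R_\ell(x_\ell):x_\ell\in X(\Q_\ell)\Big\}
\]
is a finite set, defined by local data. For $Z\in\Sym^0$, put $\rho_Z(x)=\tr(ZR_p(x))$.

The next proposition extends an argument of Dogra and Le Fourn \cite{DLF}.

\begin{proposition}\label{prop:CH}
We have $h(P,c_Z)=0$ for all $P\in J(\Q)$.
\end{proposition}

\begin{proof}
Consider the bundle $\mathcal M=(u\phi\times Zu\phi)^*\calP$ on $Y\times Y$. The Hecke correspondences span the endomorphisms of $J_Y$. So in $\Pic(Y\times Y)\otimes\Q$ we can write
\[
\mathcal M=\sum_at_aT_a+\mathrm{pr}_1^*M_1+\mathrm{pr}_2^*M_2.
\]
The map $u\phi$ sends cusps to torsion points, so $\mathcal M$ is torsion on each horizontal or vertical fiber over a cusp. Since the $T_a$ preserve cusps, restriction to these fibers shows that $M_1,M_2\in\Q\xi$.

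Now restrict to the diagonal. If $a\in\Q^\times H$, then $T_a$ is the diagonal. Its restriction is minus the canonical class, which is represented by the divisor of $dj$, where $j$ is the $j$-invariant. That divisor lies above $j=0,1728,\infty$. If $a\notin\Q^\times H$, then an equality $[\tau,k]=[\tau,ka]$ in the adelic uniformization of $Y$ forces $\tau$ to be fixed by a nonscalar element of $\GL_2(\Q)$. So $T_a$ meets the diagonal only in cusps and CM points.

It follows that a multiple of $\phi^*c_Z$ is represented by a divisor as in Lemma~\ref{lem:CM}. Since $\phi_*\phi^*=\deg\phi$, the components of $c_Z$ at newforms of analytic rank at least $2$ vanish. At every other newform $h_f=0$.
\end{proof}

\subsection{Independence of the local heights}
The following statement is an analogue of the Zariski density of the unipotent Albanese map used in \cite{BD1}. We give a direct proof, which needs no rational base point.

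\begin{proposition}\label{prop:indep}
If $\Phi$ is a nonzero polynomial function on $\Sym^0$, then $\Phi\circ R_p$ has finitely many zeros on $X(\Q_p)$.
\end{proposition}

\begin{proof}
Suppose not. By compactness and local analyticity, $\Phi\circ R_p$ vanishes on a nonempty open set $U$.

We first compute $d\rho_Z$ when $Z$ is one of the $Z_k$. Write $j_Z=(u_1,u_2)$. Choose divisors $D^1,D^2$ on $X\times X$ over $\Q_p$, without common component, whose fibers $D^k_x$ represent $u_k(x)$. Choose differentials of the third kind $\nu^k_x$ with residue divisors $D^k_x$, depending rationally on $x$. Outside a finite set,
\[
\rho_Z(x)=h_p(D^1_x,D^2_x)+\log_pr(x)
\]
for a rational function $r$.

The family $\nu^k_x$ is a rational map $X\dashrightarrow J^\natural$ lifting $u_k$. Put $H^k_i(x)=\lambda_i(\Psi\nu^k_x)$. Then $dH^k_i$ is the pullback of the invariant differential $\lambda_i$ on $J^\natural$. Invariant differentials on $J^\natural$ are canonically identified with $H^1_{\dR}(J)$, and $dH^k_i$ is a differential of the second kind with class $u_k^*\lambda_i$.

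Differentiate $h_p(D^1_x,D^2_y)$ in $y$ using \eqref{eq:CG}, and in $x$ using symmetry. Setting $y=x$ gives
\[
d\rho_Z=\theta-\sum_i\big(H^1_i\,u_2^*\omega_i+H^2_i\,u_1^*\omega_i\big),
\]
where $\theta$ is a rational differential and the $\omega_i$ are viewed on $J$. Extend the $\omega_i$ to differentials of the second kind $\omega_1,\dots,\omega_{2g}$ forming a basis of $H^1_{\dR}(X_F)$. Let $I_1,\dots,I_{2g}$ be primitives near a general point $x_0\in U$. After changing $\theta$, we obtain
\begin{equation}\label{eq:drho}
d\rho_Z=\theta-\sum_{i,j}t_{ij}I_i\,\omega_j.
\end{equation}
Here, identifying $H^1_{\dR}(J)$ with $H^1_{\dR}(X)$, the $t_{ij}$ are the coordinates of the tensor
\[
t_Z=d^3(1\otimes Z^*+Z^*\otimes1)\sum_{i=1}^g\lambda_i\otimes\omega_i\in H^1_{\dR}(X_F)\otimes H^0(X_F,\Omega^1).
\]
By linearity, \eqref{eq:drho} holds for all $Z\in\Sym^0$.

The images of the $\lambda_i$ in $H^1(X_F,\calO)$ form, up to a common sign, the basis Serre dual to the $\omega_i$. As $Z$ is self-adjoint, the image of $t_Z$ in $H^1(\calO)\otimes H^0(\Omega^1)=\End H^0(\Omega^1)$ is $\pm2d^3Z^*$. If $t_Z$ were symmetric, it would lie in $H^0(\Omega^1)^{\otimes2}$ and this image would be zero. Hence $t_Z$ is symmetric only for $Z=0$.

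Now work in the field of Laurent series at $x_0$, whose field of constants is $F$. Recall Ostrowski's theorem \cite{Kol}: if elements with derivatives in a differential subfield $K\supset F$ are algebraically dependent over $K$, then a nontrivial $F$-linear combination of them lies in $K$. Taking $K=F(X)$ shows that the $I_j$ are algebraically independent over $F(X)$. So $K_1=F(X)(I_1,\dots,I_{2g})$ carries derivations $\partial_j=\partial/\partial I_j$, and these commute with differentiation along $X$.

The functions $\rho_{Z_k}$ have derivatives in $K_1$ and are algebraically dependent by assumption. Hence $\rho_Z\in K_1$ for some nonzero $Z\in\Sym^0$. Applying $\partial_i$ to \eqref{eq:drho} and integrating gives
\[
\partial_i\rho_Z=-\sum_jt_{ij}I_j+\text{constant}.
\]
Thus $t_{ij}=-\partial_j\partial_i\rho_Z$ is symmetric in $i$ and $j$, a contradiction.
\end{proof}

\subsection{Rational points}
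Recall that $\kappa=\sum_f\max(0,m_f-n_f+1)$. Write $\disc$ for the discriminant of the characteristic polynomial of a matrix.

\begin{theorem}\label{thm:main}
Let $X$ and $p$ satisfy Assumption~\ref{hyp:qc}. Form $R_p$ using the splitting $\bigoplus W_{f_i}$ of Definition~\ref{def:Wf}.
\begin{enumerate}
\item For every $x\in X(\Q)$ there are $C\in S$ and $\tau\in F$ such that
\begin{equation}\label{eq:main}
\rank\,(R_p(x)+C+\tau I)_f\leq n_f-1\qquad\text{for every newform $f$ in $J$.}
\end{equation}
\item Suppose $\kappa\geq2$. Then every $x\in X(\Q_p)$ that satisfies \eqref{eq:main} for some $C$ and $\tau$ is a zero of the locally analytic function
\[
\prod_{C\in S}\disc(R_p(x)+C),
\]
and this function has finitely many zeros.
\item Let $Z\in\Sym^0$ be nonzero and supported on blocks with $n_f=1$. Then the local height $\rho_Z$ has finite fibers, and it maps $X(\Q)$ into $\{-\tr(ZC):C\in S\}$.
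\item We have $\kappa\geq2$ if at least two of $f_1,\dots,f_g$ have analytic rank at most $1$. We also have $\kappa\geq2$ if $\sum_fm_fn_f<g+\rho(J)-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x\in X(\Q)$ and $P=u(x)$. For each basis element $Z$, Proposition~\ref{prop:CH} and \eqref{eq:gram} give
\[
\sum_v\tr(ZR_v(x))=h(P,dZP-c_Z)=d\tr(ZG(P)).
\]
So $dG(P)-\sum_vR_v(x)$ is orthogonal to $\Sym^0$, and is therefore a scalar matrix $\tau I$. Taking $C=\sum_{\ell\neq p}R_\ell(x)$, part (1) follows from \eqref{eq:gram}.

If \eqref{eq:main} holds, then $-\tau$ is an eigenvalue of $R_p(x)+C$ of multiplicity at least $\kappa$. For $\kappa\geq2$ the discriminant vanishes. The space $\Sym^0$ contains diagonal matrices with distinct entries, so $A\mapsto\disc(A+C)$ is a nonzero polynomial on it. Proposition~\ref{prop:indep} gives (2).

In (3), the matrix $R_p(x)+C+\tau I$ of part (1) vanishes on the blocks supporting $Z$. Hence $\rho_Z(x)=-\tr(ZC)$. The fibers are finite by Proposition~\ref{prop:indep}.

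The first claim in (4) is clear. The inequality in the second says that
\[
\sum_f\tfrac12m_f(m_f+3-2n_f)\geq2.
\]
A term with $n_f>m_f$ is at most $0$, and a term with $n_f=m_f$ is at most $1$. If $\kappa\leq1$, every term is of one of these two kinds and at most one is of the second, so the inequality fails.
\end{proof}

\begin{example}
Suppose that every $f_i$ has analytic rank $1$. Let $h^\eta$ be the height for the splitting spanned by the chosen vectors $\eta$. By \eqref{eq:change},
\[
h^\eta(P,Q)=\sum_{i=1}^g\gamma_{f_i}\log(P_i)\log(Q_i)\qquad\text{on }J(\Q).
\]
Moreover, $\rho_Z$ is the local height for $\eta$ minus this bilinear expression evaluated on $j_Z$. In the setting of \cite{Has}, take $B=\phi(\infty)$, $\omega=f^\sigma dq/q$, and the unit root splitting. Up to sign conventions, Hashimoto's constants are then $\alpha_\sigma=\gamma_{f^\sigma}$, and her quadratic Chabauty function is $\rho_Z$. Thus her theorem corresponds to part (3) in this special case.
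\end{example}

We next show that the rank conditions lose no information. When no newform in $J$ has analytic rank $0$, the hypotheses below are predicted by the conjectures of Birch and Swinnerton-Dyer, their $p$-adic analogues, and the nondegeneracy conjecture for $p$-adic heights. They hold for forms of analytic rank $1$ by Theorem~\ref{thm:GZK} and \eqref{eq:change}.

\begin{proposition}\label{prop:sharp}
For each $f$ in $J$, assume that $M_f=A_f(\Q)_\Q\otimes_{E_f}F$ has dimension $n_f$, and that the height for some splitting is nondegenerate on $M_f$. Then the Zariski closure of $\{((\log P_i)_i,G(P)):P\in J(\Q)\}$ is
\[
\mathbf A^g\times\{G\in\Sym:\rank\,(G)_f\leq n_f-1\text{ for all }f\}.
\]
In particular, if $\kappa\leq1$, then the logarithms and the heights $h(P,Z_kP)$ satisfy no polynomial relation on $J(\Q)$.
\end{proposition}

\begin{proof}
The group $J(\Q)$ is Zariski dense in $\bigoplus_iM_{f_i}\otimes\overline F$, so we may let $P$ range over this space. The form $h_f$ is degenerate on $M_f$ by \eqref{eq:rank}, while $h_f+t\log\otimes\log$ is nondegenerate for some $t$. So the radical of $h_f$ is a line on which $\log$ is nonzero, and $h_f$ is nondegenerate on the complement $\ker(\log)$.

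The logarithms of $P$ depend only on its components in the radicals, and $G(P)$ depends only on its components in the complements. Over $\overline F$, every symmetric matrix of rank at most $n_f-1$ is a Gram matrix of vectors in a nondegenerate space of dimension $n_f-1$. This proves the first claim.

If $\kappa\leq1$, the rank conditions amount to at most one equation $\det(G)_f=0$. It can always be met by adding a scalar matrix, so the closure surjects onto $\mathbf A^g\times\Sym/\langle I\rangle$.
\end{proof}

\subsection{Atkin--Lehner quotients}
Let $X_0(N)^*$ be the quotient of $X_0(N)$ by the full Atkin--Lehner group, with Jacobian $J^*(N)$ and genus $g^*(N)$. We use three known results, the first two of which are computations.
\begin{enumerate}[label=(\roman*)]
\item If $g^*(N)\leq1$, then $N\leq238$. For a prime $q$, the condition $g^*(q)=0$ forces $q\leq71$, and $g^*(q)=1$ forces $q\leq131$. See the lists in \cite[Appendix]{BG}, \cite[Theorem~3.2]{BKS} and \cite[Proposition~4.5]{AABC}.
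\item Newforms of level at most $238$ have analytic rank at most $1$. Newforms of level at most $10^4$ have analytic rank at most $2$, except for one form of the prime level $5077$. See \cite{LMFDB} and \cite[\S\S9--10]{Best}.
\item If $q$ is prime and $g^*(q)\geq2$, then $J^*(q)$ contains two newforms of analytic rank $1$ \cite[Theorem~1.2]{DLF}.
\end{enumerate}

\begin{corollary}\label{cor:AL}
Let $X$ be a quotient of $X_0(N)$ by any group of Atkin--Lehner involutions, of genus at least $2$. Then $J$ contains at least two newforms of analytic rank at most $1$, counted with multiplicity. Hence, at every prime of good reduction, Theorem~\ref{thm:main} gives a finite subset of $X(\Q_p)$ containing $X(\Q)$.
\end{corollary}

\begin{proof}
If $g^*(N)\leq1$, apply (i) and (ii). Otherwise it is enough to find the two forms in $J^*(N)$.

Let $f$ have level $N_f\mid N$. Let $\epsilon_q$ be its Atkin--Lehner sign at $q$, with $\epsilon_q=1$ for $q\nmid N_f$. The old space of $f$ is a tensor product, over $q\mid N$, of spaces of dimension $k_q+1$, where $k_q=\ord_q(N/N_f)$. On the factor at $q$, the involution $w_q$ acts as $\epsilon_q$ times the reversal of a basis. Its fixed space has dimension $\lceil(k_q+1)/2\rceil$ if $\epsilon_q=1$, and $\lfloor(k_q+1)/2\rfloor$ otherwise. Both are nondecreasing in $k_q$. So $J^*(N')$ is an isogeny factor of $J^*(N)$ whenever $N'\mid N$.

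We may therefore assume that every proper divisor $N'$ of $N$ has $g^*(N')\leq1$, and hence $N'\leq238$. If $N$ is prime, apply (iii).

Suppose $N$ is composite and at most $10^4$. Forms of level $N$ in $J^*(N)$ have odd analytic rank, which is $1$ by (ii). Forms of lower level have analytic rank at most $1$, again by (ii). So all $g^*(N)\geq2$ forms qualify.

Finally, suppose $N>10^4$ is composite, with least prime factor $q$. From $N/q\leq238$ we get $q>42$, so $q'=N/q$ is prime. Since $71\cdot131<10^4$, (i) gives $g^*(q)=g^*(q')=1$. If $q\neq q'$, the forms in $J^*(q)$ and $J^*(q')$ qualify by (ii). If $q=q'$, the multiplicity formula shows that every newform of level $q$ occurs in $J^*(q^2)$. There are at least two of them, and (ii) applies.
\end{proof}

\begin{example}
Let $X=X_{\mathrm{ns}}^+(q)$ for a prime $q\geq13$. Its Jacobian contains two newforms of analytic rank $1$ \cite{DLF}. So Theorem~\ref{thm:main} gives a finite set containing $X(\Q)$ at every $p\neq q$, whether or not $X$ has a rational point.
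\end{example}

\end{document}
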